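\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\def\cost{\mathit{cost}}
\def\OPT{\mathit{OPT}}
\def\eps{\varepsilon}
\def\List{\mathcal{L}}

\title{A Nearly Optimal Approximation Scheme for the Tree Search Problem with Non-uniform Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
An unknown vertex of an $n$-vertex tree is to be found by edge queries. Each query has a known cost and tells on which side of the edge the vertex lies. The goal is a strategy of minimum worst-case cost.

The best known polynomial-time guarantee is the $O(\sqrt{\log n})$-approximation of [Dereniowski et al.\ ICALP 2017], and it has been open whether a constant factor can be achieved.

We give a $(1+\eps)$-approximation that runs in time $2^{O(\eps^{-1}\log^4(1/\eps))}n^{1+o(1)}$. In polynomial time it reaches the ratio $1+O((\log\log n)^4/\log n)$. The algorithm also handles vertex queries, in trees and in graphs of bounded treewidth. We further show that, under the Exponential Time Hypothesis, neither time $2^{o(1/\eps)}n^{O(1)}$ nor the ratio $1+o(1/\log n)$ in polynomial time is possible, even on spiders.
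\end{abstract}

\section{Introduction}

Binary search locates an element of a sorted list by repeatedly cutting the list in two. The same procedure makes sense in a tree, where it models the search in a hierarchy or for a faulty part of a structured system \cite{BFN}. If all tests cost the same, optimal strategies are well understood. If the costs differ, a cheap test may have to be preferred to a balanced one, and the problem becomes much harder. We study this second case.

\smallskip
\noindent{\sc The Tree Search Problem with non-uniform costs}

{\em Input}: A tree $T$ on $n$ vertices and a rational cost $c(e)\ge0$ for each edge $e$.

{\em Output}: An adaptive strategy that identifies an unknown {\em target} vertex at minimum worst-case total cost. A query to the edge $e$ costs $c(e)$ and reveals the component of $T-e$ that contains the target.

\smallskip
A strategy is represented by its decision tree, and $\OPT$ denotes the minimum worst-case cost. We also consider {\em vertex queries} in a connected graph. Here a query to $v$ either reports that $v$ is the target, or deletes $v$ from the graph of remaining candidates and returns the component containing the target. One may stop as soon as one candidate is left \cite{DKUZ}, or insist that the target itself be queried. Our algorithm covers both conventions.

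\smallskip
\noindent{\bf Previous results and related work.}
With uniform costs the problem is known as edge ranking and is solvable in linear time \cite{LamYue,MOW}. For non-uniform costs, Dereniowski \cite{Der} proved NP-hardness and gave an $O(\log n)$-approximation. Cicalese, Jacobs, Laber and Valentim \cite{CJLV} proved strong NP-hardness for diameter 6 and for maximum degree 3, and obtained the ratio $O(\log n/\log\log\log n)$. Cicalese, Keszegh, Lidick\'y, P\'alv\"olgyi and Valla \cite{CKLPV} improved the ratio to $O(\log n/\log\log n)$. They also proved NP-hardness on {\em spiders}, the trees with at most one vertex of degree above two, by a reduction from Knapsack.

The closest work to ours is that of Dereniowski, Kosowski, Uzna\'nski and Zou \cite{DKUZ}. For both edge and vertex queries in trees, they gave a $(1+\eps)$-approximation in time $n^{O(\log n/\eps^2)}$ and derived from it a polynomial-time $O(\sqrt{\log n})$-approximation. The latter has remained the best ratio known (see the overview in \cite{Szy26}), and the existence of a constant-factor approximation is posed as an open question in \cite{BDO}. Better ratios are known for monotonic costs \cite{DW} and for costs that are close to monotonic \cite{Szy25}.

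\smallskip
\noindent{\bf Our results.}
In Section 3 we prove that the problem has an efficient polynomial-time approximation scheme. Throughout, logarithms are binary unless a base is shown, $n\ge4$, and an arithmetic operation on costs takes unit time.

\begin{theorem}\label{thm:main}
For $0<\eps\le1/2$, a strategy of cost at most $(1+\eps)\OPT$ for the Tree Search Problem with non-uniform costs can be computed deterministically in time
\[
n\cdot\Bigl(\frac{\log n}{\eps}\Bigr)^{O((\log\log n)^3/\eps)} .
\]
In particular, the time is at most $2^{O(\eps^{-1}\log^4(1/\eps))}\,n^{1+o(1)}$, and the ratio $1+O((\log\log n)^4/\log n)$ is achievable in polynomial time. The same holds for vertex queries in connected graphs of any fixed treewidth.
\end{theorem}

In Section 4 we show that little room for improvement is left. We write ETH for the Exponential Time Hypothesis.

\begin{theorem}\label{thm:hard}
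The Tree Search Problem with non-uniform costs is strongly NP-hard on spiders of diameter 10. Under ETH, on these spiders there is no $(1+\eps)$-approximation running in time $2^{o(1/\eps)}n^{O(1)}$, and no polynomial-time $(1+o(1/\log n))$-approximation.
\end{theorem}

Thus, under ETH, the best ratio achievable in polynomial time is $1+(\log n)^{-1+o(1)}$. We do not know whether the factors $\log^4(1/\eps)$ and $(\log\log n)^4$ in Theorem~\ref{thm:main} can be removed.

The scheme of \cite{DKUZ} divides time into $\Theta(\log n/\eps^2)$ boxes and records the load of each box. We also record loads, but we use no common time grid. We view a strategy as a linear order of the queries. The main step is to show that, in some nearly optimal order, every cluster of a balanced decomposition occupies only $O((\log\log n)^3/\eps)$ intervals. Dynamic programming then finds such an order.

The pattern of making a solution cross every cluster boundary few times goes back to Arora \cite{Arora}. Dynamic programming over tree decompositions was used for the unweighted vertex problem in \cite{Rankings,RRSS}. Keeping one partial solution per rounded state is a standard device \cite{IK}.

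\smallskip
\noindent{\bf More about applications.}
Read backwards, a decision tree is a parallel schedule for assembling a product whose joints form a tree \cite{Der,CKLPV}. So Theorem~\ref{thm:main} approximates the minimum assembly time. With vertex queries, if the target must be queried, the optimum is the minimum weighted height of an elimination tree. So the theorem also gives an approximation scheme for weighted treedepth on graphs of bounded treewidth.

\section{Basic reductions and notation}

In this section we restate the problem in terms of linear orders, round the costs, and recall the decomposition that we use.

Let $G=(V,E)$ be a connected graph with vertex weights $w\ge0$. An {\em order} $\pi$ is a linear order $\prec$ of $V$. Let $G_u$ be the subgraph induced by $u$ and the vertices after $u$. We call $u$ an {\em ancestor} of $x$ if $u\ne x$ and the two vertices are connected in $G_u$. For $C\subseteq V$, let $\cost_\pi(x,C)$ be the total weight of the ancestors of $x$ that lie in $C$. Put
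\[
\cost(\pi)=\max_{x\in V}\cost_\pi(x,V),\qquad \OPT=\min_\pi\cost(\pi).
\]

An order defines a strategy with vertex queries: while more than one candidate remains, query the first of them. Every strategy without redundant queries arises in this way, as we see by listing its decision tree from the top down. For the target $x$, the strategy queries the ancestors of $x$ and possibly $x$ itself. If $x$ is queried, then all these queries are ancestors of some other vertex. Hence the worst-case cost is exactly $\cost(\pi)$.

The other two variants reduce to this one. For edge queries the reduction is that of \cite{DKUZ}.

\begin{lemma}\label{lem:reduce}
Consider an instance with edge queries in a tree, or with vertex queries where the target must be queried. In linear time it can be transformed into an instance $(G,w)$ with $O(n)$ vertices, the same treewidth and the same optimum, so that every order of cost at most $2\,\OPT$ yields a strategy of the same cost.
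\end{lemma}

\begin{lemma}\label{lem:round}
Let $0<\eps\le1/3$. To find an order of cost at most $e^{3\eps}\OPT$, it suffices to find an $e^{2\eps}$-approximate order for the same graph with integer weights between $1$ and $3n^2/\eps+1$.
\end{lemma}

Both proofs are in the appendix. From now on the weights are such integers and $\eps\le1/3$.

For vertices $x,y$, let $\beta(x,y)$ be the last vertex $v$ such that $x$ and $y$ belong to the same component of $G_v$. Thus
\[
x\text{ and }y\text{ are connected in }G_v\quad\Longleftrightarrow\quad v\preceq\beta(x,y).
\]
Note that $\beta(x,x)=x$. In a tree, $\beta(x,y)$ is the earliest vertex on the path between $x$ and $y$.

\begin{proposition}[\cite{Bod,BH}]\label{prop:decomp}
For fixed $k$, given an $n$-vertex graph of treewidth at most $k$, one can compute in linear time a rooted binary tree decomposition of width at most $3k+2$ and depth $O(\log n)$.
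\end{proposition}

Fix such a decomposition. Let $b=3k+3$, so that $b=6$ for trees, and let $h=\Theta(\log n)$, $h\ge2$, be an upper bound on the depth. Constants in $O(\cdot)$ may depend on $b$.

The {\em cluster} of a node is the set of vertices that occur only in bags of the subtree rooted at that node. We discard empty clusters. Clusters inherit their {\em levels} and {\em children} from the nodes, and the only cluster of level $0$ is $V$. The {\em terminals} of a cluster $C$ are the vertices outside $C$ with a neighbor in $C$. They form the set $N(C)$. Let $F(C)$ be the set of vertices of $C$ that lie in no child of $C$. The definition of a tree decomposition gives two facts.

\begin{itemize}
\item[(C1)] The set $F(C)\cup N(C)$ lies in the bag of the node of $C$, so it has at most $b$ elements.
\item[(C2)] Distinct clusters of the same level are disjoint, and no edge joins them.
\end{itemize}

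A {\em run} of $C$ in an order is a maximal interval consisting of vertices of $C$.

\section{The Algorithm}

We first show that some nearly optimal order has few runs in every cluster. We then show that a cluster with few runs can be described by a short signature, and we build the order bottom-up, keeping one partial solution for each signature.

\smallskip
\noindent{\bf Postponing a cluster.}
Suppose that an order is cut into intervals, called {\em windows}. To {\em postpone} the cluster $C$, we do the following in each window that meets $C$. We move the vertices of $C$, keeping their relative order, so that they stand together at the place of the last of them. The next lemma shows that, with suitable windows, this harms only targets inside $C$.

\begin{lemma}\label{lem:postpone}
Suppose that, for all $a,a'\in N(C)$, including $a=a'$, the vertex $\beta(a,a')$ is a window by itself. Let $\pi'$ be obtained from $\pi$ by postponing $C$. Let $u$ be an ancestor of $z$ in $\pi'$ but not in $\pi$, and let $W$ be the window of $u$. Then $z\in C$, $u\notin C$, and $W$ meets $C$. Moreover, there is a terminal $a$ such that, in $\pi$, the vertex $u$ is an ancestor of $a$ and $\beta(a,z)\in W$.
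\end{lemma}

\begin{proof}
The symbols $\prec$, $G_v$ and $\beta$ refer to $\pi$. The set of vertices after $u$ can gain elements only if $u\notin C$ and $W$ meets $C$, and it then gains only vertices of $C\cap W$. In particular $W$ has at least two vertices, so $u$ is not a terminal.

Let $Q$ be a path from $u$ to $z$ on which $u$ is the earliest vertex in $\pi'$. It does not lie in $G_u$, so it meets $C$, and hence it contains a terminal. Let $a$ be the first terminal along $Q$. The part of $Q$ from $u$ to $a$ avoids $C$, so it lies in $G_u$. Thus $u$ is an ancestor of $a$ in $\pi$.

Let $s$ be the first vertex of $W$. The whole of $Q$ lies in $G_s$, so $\beta(a,z)\succeq s$. Also $\beta(a,z)\prec u$, since otherwise $u$ would be an ancestor of $z$ in $\pi$. Hence $\beta(a,z)\in W$.

Finally, suppose that $z\notin C$, and let $a'$ be the last terminal along $Q$. The part of $Q$ from $a'$ to $z$ avoids $C$, so it lies in $G_u$. We have $\beta(a,a')\succeq s$. Since $\beta(a,a')$ is a window by itself, it comes after $W$. So $a$ and $a'$ are connected in $G_u$, and therefore so are $u$ and $z$. This is a contradiction.
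\qed\end{proof}

\noindent{\bf An order with few runs.}
Let $L=\lfloor\log h\rfloor+1$, so that $L=O(\log\log n)$.

\begin{proposition}\label{prop:runs}
There is an order of cost at most $(1+\eps)\OPT$ in which every cluster has at most $M=O(L^3/\eps)$ runs.
\end{proposition}

\begin{proof}
For $1\le\ell\le h$, let $p(\ell)$ be $\ell$ minus the largest power of two dividing $\ell$. This is the indexing used in Fenwick's trees \cite{Fenwick}. It has two properties.

\begin{itemize}
\item[(P1)] Iterating $p$ leads from any $\ell$ to $0$ in at most $L$ steps, since each step erases a binary digit $1$.
\item[(P2)] Each integer lies in at most $L$ of the intervals $[p(\ell),\ell)$, since they have at most $L$ different lengths and those of equal length are disjoint.
\end{itemize}

Put $\gamma=\eps/(4bL)$. We start from an optimal order and treat the clusters one at a time, first those of level $1$, then those of level $2$, and so on. To treat a cluster $C$ of level $\ell$, let $\hat C$ be the cluster of level $p(\ell)$ that contains it. We mark the following vertices of the current order.

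\begin{itemize}
\item We mark $\beta(a,a')$ for all $a,a'\in N(C)$.
\item For each $a\in N(C)$, we scan the ancestors of $a$ that lie in $\hat C\setminus C$, from first to last, and add their weights to a counter whose initial value is $\OPT/h$. We mark each vertex at which $\lfloor\log_{1+\gamma}(\text{counter})\rfloor$ increases.
\end{itemize}

We cut the order at both ends of every run of $\hat C$ and on both sides of every marked vertex. With these windows we postpone $C$.

\smallskip
{\em The cost.} Fix a vertex $z$. Let $A$ be the set of vertices that are ancestors of $z$ at some moment of the process. By Lemma~\ref{lem:postpone}, $z$ gains ancestors only when a cluster $C$ containing $z$ is treated. Consider such a step. For $a\in N(C)$, let $W_a$ be the window containing $\beta(a,z)$. Each new ancestor of $z$ is, for some $a$, an ancestor of $a$ in $W_a\setminus C$, where $W_a$ meets $C$. Such a window lies in $\hat C$. It has at least two vertices, so it contains no marked vertex.

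Let $t$ be the value of the counter of $a$ just before this window. The counter stays below $(1+\gamma)t$ throughout $W_a$. So the ancestors of $a$ in $W_a\setminus C$ weigh at most $\gamma t$ in total. The vertices counted in $t$ are ancestors of $a$ that precede $\beta(a,z)$, and so they are ancestors of $z$ too. Summing over the terminals, we see that the weight gained by $z$ in this step is at most
\begin{equation}\label{eq:gain}
b\gamma\Bigl(\frac{\OPT}{h}+w\bigl(A\cap(\hat C\setminus C)\bigr)\Bigr).
\end{equation}

There is at most one such step for each level $\ell$. Take a vertex $u$, and let $i$ be the deepest level at which $u$ and $z$ share a cluster. If $u$ belongs to the set $\hat C\setminus C$ of the step at level $\ell$, then $p(\ell)\le i<\ell$. By (P2), this happens for at most $L$ levels. Adding up (\ref{eq:gain}) gives
\[
w(A)\le\OPT+b\gamma\,\OPT+b\gamma L\,w(A)\le\Bigl(1+\frac\eps4\Bigr)\OPT+\frac\eps4\,w(A).
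\]
Hence $w(A)\le(1+\eps)\OPT$. So the order has cost at most $(1+\eps)\OPT$ at every moment.

\smallskip
{\em The runs.} By the last statement, no counter exceeds $\OPT/h+2\,\OPT$. Therefore each step marks at most
\[
\mu=b^2+b\,\bigl\lceil1+\log_{1+\gamma}(1+2h)\bigr\rceil=O(L^2/\eps)
\]
vertices. If $\hat C$ has $r$ runs when $C$ is treated, then at most $r+2\mu$ windows lie in $\hat C$. So $C$ has at most $r+2\mu$ runs afterwards.

Later steps do not increase this number. Indeed, a cluster $C'$ treated later is contained in $C$ or disjoint from it. Write the order as a binary word that indicates membership in $C$. All vertices of $C'$ carry the same letter. So postponing $C'$ deletes some letters and reinserts each of them next to an equal letter, which creates no new run.

Since $V$ has one run, (P1) shows that every cluster ends with at most $M=1+2\mu L$ runs.
\qed\end{proof}

\noindent{\bf Plans and signatures.}
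A {\em plan} for a cluster $C$ is a sequence $\sigma=(\sigma_1,\dots,\sigma_m)$ of nonempty lists, called {\em blocks}, which together list every vertex of $C\cup N(C)$ once. Each terminal must be a block by itself, and there may be at most $M$ other blocks. An order in which $C$ has at most $M$ runs {\em induces} a plan, whose blocks are the runs of $C$ and the terminals.

Let $H=G[C\cup N(C)]$. For vertices $x,y$ of $H$, let $J(x,y)$ be the largest $j$ such that $x$ and $y$ are connected in $H[\sigma_j\cup\dots\cup\sigma_m]$, or $0$ if there is none. For a terminal $a$, the number $J(a,a)$ is the index of its block. The {\em type} of $x\in C$ is the vector $(J(x,a))_{a\in N(C)}$.

The terminals may also be connected outside $C$. Suppose that $\pi$ induces $\sigma$. For terminals $a,a'$, let $K(a,a')$ be the largest $j$ such that $a$ and $a'$ are joined by a path in $G-C$ with no vertex before $\sigma_j$, or $0$ if there is none. We call the matrix $K$ the {\em context} of $C$ in $\pi$. A path between vertices of $H$ leaves and re-enters $H$ at terminals, which gives the following rule.

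\begin{quote}
A vertex $u\in\sigma_j\cap C$ is an ancestor of another vertex $x$ of $H$ if and only if the two are connected after we add to $H$ the edges $aa'$ with $K(a,a')\ge j$ and delete the vertices before $u$.
\end{quote}

We use this rule to define ancestors for any plan $\sigma$ and any symmetric matrix $K$ with entries in $\{0,\dots,m\}$.

Let $\rho=\eps/(h+1)$. The {\em rounded value} of an integer $y\ge1$ is $\lceil\log_{1+\rho}y\rceil$, and that of $0$ is $-1$. If $y$ and $y'$ have the same rounded value, then $y'\le(1+\rho)y$. The {\em signature} of $(\sigma,K)$ consists of the following data.

\begin{itemize}
\item[(S1)] The number $m$, the matrix $K$, and $J(a,a')$ for all terminals $a,a'$.
\item[(S2)] For each $j$ and each $S\subseteq N(C)$, the rounded total weight of those $u\in\sigma_j\cap C$ that are ancestors of the terminals in $S$ and of no other terminal.
\item[(S3)] The set of types that occur. For each of them, the rounded maximum, over $x\in C$ of that type, of the total weight of the ancestors of $x$ in $C$.
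\end{itemize}

Plans with the same signature can be exchanged at a small loss.

\begin{lemma}\label{lem:exchange}
Let $\pi$ induce the plan $\sigma$ for $C$, with context $K$. Let $(\sigma',K)$ have the same signature as $(\sigma,K)$, and let $\pi'$ be obtained from $\pi$ by replacing each $\sigma_j$ with $\sigma'_j$. Then for every vertex $x$ there is a vertex $x'$ such that
\begin{itemize}
\item[(i)] outside $C$, the ancestors of $x$ in $\pi'$ are exactly the ancestors of $x'$ in $\pi$;
\item[(ii)] $\cost_{\pi'}(x,C)\le(1+\rho)\,\cost_\pi(x',C)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (S1), the terminals have the same indices in both plans. So $\pi'$ induces $\sigma'$, the vertices outside $C$ keep their places relative to the blocks, and the context is again $K$.

If $x\notin C$, let $x'=x$. If $x\in C$, consider the vertices of $C$ whose type in $\sigma$ equals the type of $x$ in $\sigma'$. By (S3) such vertices exist. Let $x'$ be one of them that maximizes $\cost_\pi(x',C)$.

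To prove (i), fix $u\notin C$. In both orders, the blocks at or after $u$ are those of index at least $j$, for the same $j$. Two vertices outside $C$ are connected in $G_u$ exactly when they are connected in $G_u-C$ with the edges $aa'$ added for $J(a,a')\ge j$. By (S1), the same vertices outside $C$ are thus connected to $u$ in both orders. A vertex $y\in C$ is connected to $u$ in $G_u$ exactly when $J(y,a)\ge j$ for some terminal $a$ that is connected to $u$ in $G_u$. This condition depends only on the type of $y$. So (i) holds.

For $x\in C$, statement (ii) follows from (S3) and the choice of $x'$. Let $x\notin C$. Let $S_j$ be the set of terminals joined to $x$ by a path in $G-C$ with no vertex before the $j$th block. This set is the same in both orders. By considering the last terminal on a path to $x$, we see that a vertex of $C$ in the $j$th block is an ancestor of $x$ exactly when it is an ancestor of a terminal in $S_j$. So, in either order, the weight of the ancestors of $x$ in $C$ is the sum of the totals in (S2) over all pairs $(j,S)$ with $S\cap S_j\ne\emptyset$. Each of these totals grows by a factor of at most $1+\rho$.
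\qed\end{proof}

\noindent{\bf Assembling the plans.}
For each cluster $C$ we compute a list $\List(C)$ of plans. The {\em candidates} for $C$ are formed as follows. For each child $C'$ of $C$, choose a plan in $\List(C')$ and take those of its blocks that lie in $C'$. Add a one-vertex block for each vertex of $F(C)\cup N(C)$. Arrange these at most $2M+b$ blocks in any order, and concatenate any groups of consecutive blocks. Every plan for $C$ that can be obtained in this way is a candidate.

Each run of a child is an interval inside a run of $C$. This gives the following property.

\begin{itemize}
\item[$(*)$] If $C$ has at most $M$ runs in $\pi$, and $\pi$ induces on each child $C'$ a plan in $\List(C')$, then the plan induced on $C$ is a candidate.
\end{itemize}

\begin{algorithm}
\caption{Approximation scheme for tree search}\label{alg}
\begin{algorithmic}[1]
\State Compute the clusters by Proposition~\ref{prop:decomp}
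\ForAll{clusters $C$, from the deepest level up to level $0$}
  \State Compute the signature of $(\sigma,K)$ for every candidate $\sigma$ and every matrix $K$
  \State For each signature found, put into $\List(C)$ one candidate that produced it
\EndFor
\State Read each plan in $\List(V)$ as an order and \Return the cheapest
\end{algorithmic}
\end{algorithm}

\noindent{\bf The approximation guarantee.}
We turn the order of Proposition~\ref{prop:runs} into one that the algorithm examines.

\begin{lemma}\label{lem:apx}
Algorithm~\ref{alg} returns an order of cost at most $e^{2\eps}\OPT$.
\end{lemma}

\begin{proof}
Start with the order of Proposition~\ref{prop:runs}, and handle the levels $\ell=h,\dots,0$ in turn. We maintain the following invariant. Before level $\ell$ is handled, each cluster of level at most $\ell$ has at most $M$ runs, and the plan induced on each cluster of level $\ell+1$ is in its list.

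Let $C_1,\dots,C_s$ be the clusters of level $\ell$, and let $\pi_0$ be the current order. For $i=1,\dots,s$, let $\sigma$ and $K$ be the plan and the context of $C_i$ in $\pi_{i-1}$. By $(*)$, $\sigma$ is a candidate. Since $K$ is part of the signature, $\List(C_i)$ contains a plan $\sigma'$ such that $(\sigma',K)$ and $(\sigma,K)$ have the same signature. Let $\pi_i$ be the result of the exchange in Lemma~\ref{lem:exchange}.

The exchange replaces each run of $C_i$ by a nonempty list of vertices of $C_i$. So it preserves the number of runs of every cluster of level at most $\ell$. By (C2), it also preserves the plans induced on the other clusters of level $\ell$ and on their children. Hence $(*)$ applies at every step, and $\pi_s$ satisfies the invariant for the next level.

To bound the cost, take any vertex $x_s$. For $i=s,\dots,1$, let $x_{i-1}$ be the vertex that Lemma~\ref{lem:exchange} assigns to $x_i$ in the $i$th exchange. Compare the ancestors of $x_i$ in $\pi_i$ with those of $x_{i-1}$ in $\pi_{i-1}$. They are the same outside $C_i$, and their weight inside $C_i$ is larger by a factor of at most $1+\rho$. The sets $C_i$ are disjoint, so
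\[
\cost_{\pi_s}(x_s,V)\le(1+\rho)\,\cost_{\pi_0}(x_0,V)\le(1+\rho)\,\cost(\pi_0).
\]
After level $0$, the order is in $\List(V)$. Its cost is at most $(1+\rho)^{h+1}(1+\eps)\OPT\le e^{2\eps}\OPT$.
\qed\end{proof}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg} runs in time $n\,(h/\eps)^{O(M)}$.
\end{lemma}

The proof, a count of the signatures, is in the appendix.

\smallskip
\noindent{\em Proof of Theorem~\ref{thm:main}.}
Apply Lemmas~\ref{lem:round}, \ref{lem:apx} and~\ref{lem:time} with $\eps/6$ in place of $\eps$. The ratio is $e^{\eps/2}\le1+\eps$, and Lemma~\ref{lem:reduce} transfers it to the other variants. The running time is $n\,2^{O(X)}$, where
\[
X=\eps^{-1}(\log\log n)^3\log\frac{\log n}{\eps}.
\]
If $1/\eps\le\sqrt{\log n}$, then $X=o(\log n)$. Otherwise $\log\log n<2\log(1/\eps)$, and so $X=O(\eps^{-1}\log^4(1/\eps))$. Finally, for $\eps=\min\{1/2,(\log\log n)^4/\log n\}$ we have $X=O(\log n)$.
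\qed

\section{Tree search with non-uniform costs is strongly NP-hard on spiders}

We return to edge queries and prove Theorem~\ref{thm:hard}. We reduce from 3-SAT, keeping both the size of the spider and the cost threshold linear in the size of the formula. The choice between one item of size two and two items of size one, used below for the variables, is modeled on the hardness proof for graph balancing \cite{EKS}.

First we normalize the formula as in \cite{Tovey}. Replace the occurrences of each variable by distinct new variables, and force these to be equal by a cycle of implications. After negating some variables, each variable $i\in\{1,\dots,N\}$ has exactly one negative occurrence $i^-$ and exactly two positive occurrences $i'$ and $i''$. Here $N$ is linear in the original number of clauses. Let $Q_1,Q_2,\dots$ be the new clauses, viewed as sets of occurrences.

To each occurrence $o$ we assign a size $\alpha_o$ and a first deadline $d_o$:
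\[
\begin{array}{c|ccc}
o&\ i^-\ &\ i'\ &\ i''\ \\ \hline
\alpha_o&2&1&1\\
d_o&4i&4i&4i-1
\end{array}
\]
For $o\in Q_j$, the second deadline is $e_o=4N+3(|Q_1|+\dots+|Q_j|)$. All deadlines are at most $13N$. Put $\tau=26N+1$.

The spider has a head $r$ and one leg for each occurrence $o$. Starting from the head, this leg consists of the edges $f_o,g_o,y_o,z_o,s_o$, with costs
\[
c(f_o)=3,\quad c(g_o)=\tau-e_o,\quad c(y_o)=c(z_o)=\alpha_o,\quad c(s_o)=\tau-d_o.
\]
One more leg consists of a single edge $s_0$ of cost $\tau-13N$. We call the edges $g_o$, $s_o$ and $s_0$ {\em long}. Any two long edges together cost more than $\tau$.

The {\em spine} of a strategy is the sequence of queries made when the target is $r$. A spine query {\em ends at time} $t$ if the spine, up to and including that query, costs $t$.

\begin{proposition}\label{prop:sat}
The formula is satisfiable if and only if $\OPT\le\tau$.
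\end{proposition}

\begin{proof}
Take a satisfying assignment. The spine first goes through the variables $i=1,\dots,N$. It asks $y_{i''},y_{i'},z_{i^-}$ if $i$ is true, and $y_{i^-},z_{i''},z_{i'}$ if $i$ is false. Thus for each true occurrence $o$ the query $y_o$ ends by time $d_o-\alpha_o$, and for each false one the query $z_o$ ends by time $d_o$. If one of these answers points away from $r$, we finish within cost $\tau$ by asking $z_o$, if still needed, and then $s_o$.

Next the spine asks the edges $f_o$, clause by clause, with a true occurrence last in each clause. Suppose that the answer to $f_o$ points away from $r$. If $o$ is true, then $f_o$ ends by time $e_o$ and only $g_o$ remains. If $o$ is false, then $f_o$ ends by time $e_o-3$ and we ask $y_o$ and then $g_o$. In both cases the cost is at most $\tau$. The last spine query is $s_0$, which ends at time $\tau$.

Conversely, take a strategy of cost at most $\tau$ without redundant queries. To identify a vertex, one must query all edges incident to it. So the spine contains $s_0$ and every $f_o$, and it contains no long edge other than $s_0$. Call the first spine query in the leg of $o$ the {\em opening} of $o$. It is one of $f_o,y_o,z_o$. We have three constraints.

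\begin{itemize}
\item[(a)] The opening of $o$ ends by time $d_o$, and by time $d_o-\alpha_o$ unless it is $z_o$. Indeed, the common vertex of $z_o$ and $s_o$ is still a candidate when the opening is asked.
\item[(b)] The query $f_o$ ends by time $e_o$. Indeed, the common vertex of $f_o$ and $g_o$ is still a candidate when $f_o$ is asked.
\item[(c)] If $y_o$ does not precede $f_o$ on the spine, then $f_o$ ends by time $e_o-\alpha_o$. Indeed, the common vertex of $g_o$ and $y_o$ is then still a candidate when $f_o$ is asked.
\end{itemize}

The three openings of a variable cost at least $4$ in total, with equality only if none of them is an edge $f_o$. By (a), the openings of the variables $1,\dots,i$ all end by time $4i$. It follows that no opening is an edge $f_o$, and that the openings of variable $i$ exactly fill the time interval $[4i-4,4i]$.

By (b), the queries $f_o$ then exactly fill $[4N,13N]$, clause by clause. So every clause contains an occurrence $o$ for which $f_o$ ends at time $e_o$. By (c), $y_o$ precedes $f_o$ on the spine. The interval $[0,13N]$ is already full, so $y_o$ is the opening of $o$. Call an occurrence $o$ {\em chosen} if its opening is $y_o$. We have shown that every clause contains a chosen occurrence.

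Suppose that $i^-$ is chosen. By (a), its opening occupies $[4i-4,4i-2]$. Then the opening of $i''$ ends exactly at time $4i-1$, and that of $i'$ ends at time $4i$. By (a), neither of them is chosen. Hence some assignment makes all chosen occurrences true, and it satisfies the formula.
\qed\end{proof}

\noindent{\em Proof of Theorem~\ref{thm:hard}.}
The spider has $15N+2$ vertices, diameter $10$, and integer costs at most $\tau=O(N)$. This proves strong NP-hardness. By integrality, a $(1+1/(2\tau))$-approximation decides whether $\OPT\le\tau$.

Under ETH there is a $\delta_0>0$ such that 3-SAT with $m$ clauses cannot be solved in time $O(2^{\delta_0m})$ \cite{IPZ}. Since $\tau=O(m)$, this excludes the running time $2^{o(1/\eps)}n^{O(1)}$.

Finally, suppose that a polynomial-time algorithm has ratio $1+o(1/\log n)$, and fix $\delta>0$. For large $N$, add one-edge legs of cost zero until the spider has $\lceil2^{\delta N}\rceil$ vertices. This does not change $\OPT$, and for large $N$ the ratio is below $1+1/(2\tau)$. So satisfiability is decided in time $2^{O(\delta N)}$, where the hidden constant does not depend on $\delta$. For small $\delta$ this contradicts ETH.
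\qed

\appendix
\section*{Appendix}

\subsection*{The Proof of Lemma~\ref{lem:reduce}}

\begin{proof}
Let $\Omega$ be twice the sum of all costs, plus one. For edge queries, subdivide each edge $e$ by a vertex of weight $c(e)$, and give the original vertices weight $\Omega$. For vertex queries where the target must be queried, attach to each vertex a new leaf of weight $\Omega$. In both cases, call the vertices of weight $\Omega$ {\em heavy}. They are pairwise non-adjacent, and they represent the targets. The other vertices represent the queries.

Consider an order with all heavy vertices at the end. It describes the strategy that always makes the first query that is still relevant, and every strategy without redundant queries has this form. The ancestors of a heavy vertex are exactly the queries made for the corresponding target. Every other vertex is an ancestor of a heavy one, so the cost of the order is attained at a heavy vertex. Hence the order and the strategy have the same cost, which is less than $\Omega/2$.

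In any order of cost less than $\Omega$, each heavy vertex comes after all its neighbors. Moving the heavy vertices to the end then changes no ancestor relation. So the two optima agree, and every order of cost at most $2\,\OPT<\Omega$ yields a strategy of the same cost.
\qed\end{proof}

\subsection*{The Proof of Lemma~\ref{lem:round}}

\begin{proof}
Let $\lambda=\max_{uv\in E}\min\{w(u),w(v)\}$. The earlier end of an edge is an ancestor of the later one, so $\OPT\ge\lambda$. Now order the vertices by nondecreasing weight. Every ancestor has a later neighbor, so its weight is at most $\lambda$. Hence $\OPT\le n\lambda$, and this order is optimal if $\lambda=0$.

If $\lambda>0$, put $q=\eps\lambda/n$ and
\[
w'(v)=1+\bigl\lfloor\min\{w(v),3n\lambda\}/q\bigr\rfloor .
\]
These are integers in the required range, and $\min\{w(v),3n\lambda\}\le q\,w'(v)\le w(v)+q$. So the optimum for the weights $qw'$ is at most $\OPT+nq\le(1+\eps)\OPT$. An $e^{2\eps}$-approximate order for $w'$ therefore costs at most $e^{3\eps}\OPT<3n\lambda$ under the weights $qw'$. No vertex with $w(v)\ge3n\lambda$ is an ancestor in this order. All other vertices satisfy $w(v)\le q\,w'(v)$, so the order costs at most $e^{3\eps}\OPT$ under $w$ as well.
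\qed\end{proof}

\subsection*{The Proof of Lemma~\ref{lem:time}}

\begin{proof}
We first count the signatures of a cluster. A plan has $m\le M+b$ blocks, so there are $M^{O(1)}$ possibilities for (S1). Part (S2) has at most $2^bm$ entries.

For (S3), take $x\in C$ of nonzero type. Let $j=J(x,a^*)$ be the largest entry of the type. Then $J(x,a)=\min\{j,J(a^*,a)\}$ for every terminal $a$. So, given (S1), the type is determined by $a^*$ and $j$, and at most $bm+1$ types are possible.

The total weight is $O(n^3/\eps)$. So there are $O(\rho^{-1}\log(n/\eps))=(h/\eps)^{O(1)}$ rounded values. Since also $M=(h/\eps)^{O(1)}$, there are $(h/\eps)^{O(M)}$ signatures, and this bounds the length of every list.

A candidate is determined by at most two plans from the lists of the children, a permutation of at most $2M+b$ blocks, and a choice of concatenations. Hence there are $(h/\eps)^{O(M)}$ pairs $(\sigma,K)$ for each cluster.

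The graph $H$ has $O(|C|)$ vertices and edges. The required values of $J$ are found by at most $bm$ graph searches. To find the ancestor relation, insert the vertices from last to first, and add the edges given by $K$ at the block boundaries. Maintain the components with a union--find structure and record the merges in a forest. Traversals of this forest give (S2) and (S3). So a signature is computed in time $|C|\,(h/\eps)^{O(1)}$. At the root, the same procedure gives the exact cost of each order.

By (C2), the sizes of all clusters add up to at most $(h+1)n$. The total time is therefore $n\,(h/\eps)^{O(M)}$.
\qed\end{proof}

\end{document}
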